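\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\G}{\mathbb G}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Unbounded dynamical rank in dimension five]
{Failure of the theorem of Tits type for compact complex manifolds: unbounded dynamical rank in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact K\"ahler manifold of dimension $n$, a commutative group of automorphisms of positive entropy has rank at most $n-1$. We show that without the K\"ahler hypothesis no bound in terms of the dimension exists, even for discrete automorphism groups, and even if entropy is measured on cohomology. For each $r\ge2$ we construct a simply connected compact complex fivefold whose full automorphism group is virtually $\Z^{2r}$. All its automorphisms of infinite order have positive entropy, and the dynamical rank on cohomology is $r$. The construction also realizes every rational polyhedral norm, up to one universal factor, as a cohomological entropy function, and every positive real number as a topological entropy.
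\end{abstract}

\maketitle

\section{Introduction}

An automorphism $g$ of a compact complex manifold $X$ has a topological entropy $h(g)$ and a \emph{cohomological entropy}
$$h^{*}(g):=\log\rho(g^{*}\,|\,H^{*}(X,\C)),$$
where $\rho$ denotes the spectral radius. One always has $h(g)\ge h^*(g)$ by Yomdin \cite{Yo}, and equality holds for K\"ahler $X$ by Gromov \cite{Gr}.

In the K\"ahler case, the dimension of $X$ limits the number of independent commuting automorphisms of positive entropy. This was discovered by Dinh and Sibony \cite{DS}. The following general form was conjectured by Keum, Oguiso and Zhang \cite{KOZ}, who checked several cases, and was proved by Zhang \cite{Zh}.

\begin{theorem}[Theorem of Tits type, \cite{Zh}]\label{thm:zhang}
Let $G$ be a group of automorphisms of a compact K\"ahler $n$-fold, with no non-abelian free subgroup. After $G$ is replaced by a suitable subgroup of finite index, its elements of zero entropy form a normal subgroup $N(G)$, and $G/N(G)\cong\Z^r$ with $r\le n-1$.
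\end{theorem}

The integer $r$ is called the \emph{dynamical rank} of $G$; see \cite{Di} for a survey. Hu \cite{Hu} proved the analogous theorem for projective varieties in any characteristic. Theorem \ref{thm:zhang} also holds for all compact complex surfaces, since a surface with an automorphism of positive entropy is K\"ahler \cite{Ca}.

\vskip 4pt
Does it hold for all compact complex manifolds? One trivial phenomenon has to be set aside. A non-K\"ahler manifold may carry a holomorphic flow of positive entropy (see \cite{Gh}), and a flow contains non-discrete subgroups $\Z^r$ of every rank. These act trivially on cohomology. So the question has two meaningful forms:
\begin{itemize}
\item[(i)] for the topological entropy $h$, when $\Aut(X)$ is discrete;
\item[(ii)] for the cohomological entropy $h^*$.
\end{itemize}
In case (ii), everything except the bound on $r$ follows from \cite[Theorem 4.3]{KOZ}, applied to $H^*(X,\Z)/{\rm torsion}$.

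Our main result is that in both cases there is no bound at all.

\begin{theorem}\label{thm:main}
For every $r\ge2$ there is a simply connected compact complex manifold $Z$ of dimension $5$ such that $\Aut(Z)$ has a finite-index subgroup $G\cong\Z^{2r}$ with the following properties.
\begin{itemize}
\item[(1)] $h(g)>0$ for every $g\in G\setminus\{\id\}$.
\item[(2)] $N^*(G):=\{g\in G\mid h^*(g)=0\}$ is a subgroup, and $G/N^*(G)\cong\Z^r$. Every $g\in G\setminus N^*(G)$ has spectral radius $>1$ already on $H^3(Z,\C)$.
\end{itemize}
\end{theorem}

Taking products with projective spaces, we see that the cohomological dynamical rank is unbounded in every dimension $n\ge5$. In fact the whole entropy function can be prescribed. Put
$$\alpha:=\frac{3+\sqrt5}{2},\qquad h_0:=2\log\alpha .$$
A \emph{rational polyhedral norm} on $\Z^r$ is a function $\|g\|=\max_{1\le i\le m}|\ell_i(g)|$, where the $\ell_i:\Z^r\to\Q$ are homomorphisms with trivial common kernel.

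\begin{theorem}\label{thm:norm}
For every rational polyhedral norm on $\Z^r$, there is a holomorphic action of $\Z^r$ on a compact complex fivefold such that
$$h^*(g)=h_0\,\|g\|\qquad\text{for all } g\in\Z^r .$$
The fivefold can be chosen to have trivial canonical bundle. Alternatively, it can be chosen simply connected with discrete automorphism group.
\end{theorem}

The entropy of an automorphism of a compact K\"ahler manifold is the logarithm of an algebraic integer. Nothing remains of this restriction either.

\begin{theorem}\label{thm:values}
Every positive real number is the topological entropy of an automorphism of a simply connected compact complex fivefold with discrete automorphism group.
\end{theorem}

Here is the idea. We build a family over a compact curve $B$ whose smooth fibres carry a flow of positive entropy, and which degenerates over a finite set $S\subset B$ of arbitrary size. Meromorphic functions $z$ on $B$ with zeros and poles in $S$ act on the family biregularly, running the flow for a time which depends on the fibre. On the fibre over $b\in S$ this time is proportional to $\ord_b z$, and there it becomes visible in cohomology. Each degenerate fibre thus contributes a character of its own.

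Two ingredients are classical: the holomorphic suspension of an automorphism (see \cite{Gh}, \cite{Ma}), and the toric compactification of degenerating tori due to Mumford \cite{Mu} and Nakamura \cite{Na}. Smooth non-K\"ahler families of tori go back to Blanchard \cite{Bl}, and were used in dynamics by Xu and Zhang \cite{XZ}. Non-K\"ahler threefolds fibred in degenerating $2$-tori appear in the recent papers \cite{Ya} and \cite{GTY}, and the threefold of Section 2 is of the same general kind. What is new here is the action of the functions $z$ on a suspension over such a threefold, and the resulting dynamics.

Dimensions $3$ and $4$ remain open; see also Remark \ref{rem:H2}. Since our groups are virtually abelian, they do not bear on the existence of free subgroups in the Tits alternative proper.

\section{A family of tori with skew periods}

{\bf (2.1)} Let $\G:=(\C^*)^2$. We identify $\R^2$ with $\C$ and consider the homomorphism
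$$\Log:\G\longrightarrow\C,\qquad \Log(x_1,x_2):=\log|x_1|+\sqrt{-1}\,\log|x_2| .$$
It is proper and surjective. For $\xi\in\C^*$ and $v=(m,n)\in\Z^2$ we write $\xi^v:=(\xi^m,\xi^n)\in\G$.

\medskip
{\bf (2.2)} We fix a compact connected Riemann surface $B$, a non-constant meromorphic function $u$ on $B$, and a real number $a>0$. Let $S$ be the set of zeros and poles of $u$, and put $B^\circ:=B\setminus S$. We assume that
$$k_b:=\ord_b u\quad\text{satisfies}\quad |k_b|\ge2\qquad(b\in S).$$

Let $U$ be the multiplicative group of pairs $z=(z_1,z_2)$ of meromorphic functions on $B$ having neither zeros nor poles on $B^\circ$. It contains the constants $\G$, and it acts on $B^\circ\times\G$ by
$$z(b,x):=(b,z(b)x).$$
We write $\ord_b z:=(\ord_bz_1,\ord_bz_2)\in\Z^2$. The \emph{periods} are the following two elements of $U$:
$$q_1:=(e^{a},u),\qquad q_2:=(u^{-1},e^{a}).$$

The goal of this section is the following theorem.

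\begin{theorem}\label{thm:Y}
There is a complex threefold $\tilde Y$ over $B$, containing $B\times\G$ as a dense open subset and equal to $B^\circ\times\G$ over $B^\circ$, such that:
\begin{itemize}
\item[(1)] the action of $U$ extends to a biregular action on $\tilde Y$;
\item[(2)] the group $\langle q_1,q_2\rangle\cong\Z^2$ acts on $\tilde Y$ freely and properly discontinuously, with compact quotient $Y$.
\end{itemize}
\end{theorem}

\begin{remark}
With $\C^*$ in place of $\G$ this would be impossible, because a non-constant meromorphic period has modulus $1$ somewhere on $B$. For the periods above, the vectors $\Log q_1$ and $\Log q_2$ have determinant $a^2+(\log|u|)^2$, which never vanishes.
\end{remark}

{\bf (2.3)} We first recall the local model. Triangulate $\R^2$ with vertex set $\Z^2$, the edges being the translates of the segments from $0$ to $(1,0)$, $(0,1)$ and $(1,1)$. Place this triangulation in $\R^2\times\{1\}\subset\R^3$. The cones over its simplices form a non-singular fan. Let $W$ be the associated toric manifold. It is locally of finite type, and its dense torus is $\C^*\times\G$, with coordinates $(w,x)$.

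Explicitly, each triangle with vertices $v_0,v_1,v_2$ gives a chart $\C^3\subset W$ in which
$$w=\xi_0\xi_1\xi_2,\qquad x=\xi_0^{v_0}\xi_1^{v_1}\xi_2^{v_2}.$$
So $w$ is holomorphic on $W$, and its divisor is a reduced normal crossing divisor $\sum_{v\in\Z^2}D_v$. Each $D_v$ is a smooth projective toric surface. Two distinct components meet exactly when the corresponding vertices are joined by an edge. The complement of $\bigcup_{v\ne0}D_v$ in $W$ is $\C\times\G$. The $\G$-orbits in $w^{-1}(0)$ correspond to the vertices, edges and triangles, and are isomorphic to $(\C^*)^2$, $\C^*$ and a point, respectively.

\begin{lemma}\label{lem:local}
Let $\Delta$ be the unit disc and $W_\Delta:=w^{-1}(\Delta)$.
\begin{itemize}
\item[(1)] Let $v\in\Z^2$ and let $\varepsilon:\Delta\to\G$ be holomorphic. The map $(w,x)\mapsto(w,w^v\varepsilon(w)x)$ extends to an automorphism of $W_\Delta$ sending $D_{v'}$ to $D_{v'+v}$. The map $(w,x)\mapsto(w,x^{-1})$ extends to an automorphism as well.
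\item[(2)] A subset of $\{0<|w|\le1/2\}\times\G$ is relatively compact in $W_\Delta$ if and only if the function $\Log x/\log|w|$ is bounded on it.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The triangulation is invariant under integral translations and under $-1$. Hence the monomial maps $(w,w^vx)$ and $(w,x^{-1})$ extend. The group $\G$ acts holomorphically on $W$ and preserves $w$. So $y\mapsto\varepsilon(w(y))\cdot y$ is an automorphism of $W_\Delta$.

(2) In the chart of the triangle $v_0v_1v_2$ we have
$$\frac{\Log x}{\log|w|}=\sum_{i=0}^2t_iv_i,\qquad t_i:=\frac{\log|\xi_i|}{\log|w|},\qquad\sum_{i=0}^2t_i=1 .$$
If the $|\xi_i|$ are bounded above and $|w|\le1/2$, then the $t_i$ are bounded below, hence bounded. A relatively compact set is covered by finitely many bounded subsets of charts, so the condition is necessary.

Conversely, if $\Log x/\log|w|$ lies in the triangle $v_0v_1v_2$, then all $t_i\ge0$, and $(w,x)$ lies in the closed unit polydisc of that chart. A bounded subset of $\R^2$ is covered by finitely many triangles, so the condition is sufficient.
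\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Y}]
Choose disjoint coordinate discs around the points $b\in S$, with coordinates $w=w_b$ centred at $b$. Over each disc, glue a copy of $W_\Delta$ to $B^\circ\times\G$ along $(\Delta\setminus\{0\})\times\G$. This defines $\tilde Y$. Assertion (1) follows from Lemma \ref{lem:local}(1).

On $B^\circ$ put
$$s:=\log|u|,\qquad\omega:=a+\sqrt{-1}\,s .$$
The function $\omega$ has no zero, and $\Log q_1=\omega$, $\Log q_2=\sqrt{-1}\,\omega$. Hence the function
$$\theta:B^\circ\times\G\longrightarrow\C,\qquad\theta(b,x):=\frac{\Log x}{\omega(b)},$$
satisfies
$$\theta\circ q_1^mq_2^n=\theta+m+n\sqrt{-1}.$$
Near $b\in S$ the ratio $\omega/\log|w|$ tends to $\sqrt{-1}\,k_b\ne0$. Over a compact subset of $B^\circ$ the map $\theta$ is proper. So Lemma \ref{lem:local}(2) shows that \emph{a subset of $B^\circ\times\G$ is relatively compact in $\tilde Y$ if and only if $\theta$ is bounded on it}.

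Let $V\subset\tilde Y$ be open and relatively compact, and let $C$ be a bound for $|\theta|$ on $V\cap(B^\circ\times\G)$. If $q_1^mq_2^n(V)\cap V$ is non-empty, it meets the dense set $B^\circ\times\G$, and so $|m+n\sqrt{-1}|\le2C$. Thus the action of $\Z^2$ is properly discontinuous. Its stabilizers are finite, hence trivial.

Finally, the preimage of the unit square under $\theta$ has compact closure in $\tilde Y$. The image of this closure in the Hausdorff space $Y$ is compact and dense. Hence $Y$ is compact.
\end{proof}

\section{The suspension and its two entropies}

{\bf (3.1)} Fix an elliptic curve $E$ without complex multiplication, and let $T:=E\times E=\C^2/L$. The matrices
$$A:=\begin{pmatrix}3&-1\\1&0\end{pmatrix},\qquad\sigma:=\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
act on $T$. They satisfy
$$\det A=1,\qquad\det(A-1)=-1,\qquad\sigma A\sigma=A^{-1}.$$
The eigenvalues of $A$ on $H^1(T,\C)$ are $\alpha,\alpha,\alpha^{-1},\alpha^{-1}$. Hence $h(A)=h^*(A)=h_0$.

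\medskip
{\bf (3.2)} Let $\Lambda\cong\Z^2$ be the group of automorphisms of $\tilde Y\times T$ generated by
$$\gamma_1:=(q_1,A^{-1}),\qquad\gamma_2:=(q_2,\id),$$
and put
$$X:=(\tilde Y\times T)/\Lambda .$$
By Theorem \ref{thm:Y}, $X$ is a $T$-bundle over $Y$, and so a compact complex fivefold. Let $\pi:X\to B$ be the projection and $X_b:=\pi^{-1}(b)$. The map $\pi$ has connected fibres and a section, and it is a submersion over $B^\circ$.

Since $U$ is commutative, $(z,\id)$ descends to an automorphism of $X$ for each $z\in U$. We denote it again by $z$. Define a function on $B^\circ$ by
$$\tau_z:=\re\frac{\Log z}{\omega}=\frac{a\log|z_1|+s\log|z_2|}{a^2+s^2}.$$
It extends continuously to $B$, with the values
$$\tau_z(b)=\frac{\ord_bz_2}{k_b}\qquad(b\in S).$$
This one function computes both entropies.

\begin{theorem}\label{thm:entropy}
For every $z\in U$, acting on $X$, we have
$$h(z)=h_0\max_{b\in B}|\tau_z(b)|,\qquad h^*(z)=h_0\max_{b\in S}|\tau_z(b)| .$$
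Moreover, $\log\rho(z^*\,|\,H^3(X,\C))\ge h^*(z)/2$.
\end{theorem}

All these quantities are multiplied by $N$ when $z$ is replaced by $z^N$, $N\ge1$. So, until the end of the proof, we assume that
$$\ord_bz\in k_b\Z^2\quad\text{for all }b\in S .$$
Then $\tau_z(b)$ is an integer for $b\in S$. We begin by describing the degenerate fibres.

\begin{lemma}\label{lem:fibre}
Let $b\in S$ and $\ell:=\tau_z(b)$.
\begin{itemize}
\item[(1)] $X_b$ has a finite stratification by $z$-stable subsets $O\times T$, with $O\cong(\C^*)^d$, $0\le d\le2$. On each of them, $z$ is the product of a translation of $O$ and of $A^\ell$.
\item[(2)] For every $p$ there is an injection $H^p(T,\C)\to H^{p+2}(X,\C)$ which intertwines $(A^\ell)^*$ and $z^*$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\ord_bq_1=(0,k_b)$ and $\ord_bq_2=(-k_b,0)$. So $\Lambda$ acts on the triangulation attached to $b$ as the group of translations by $k_b\Z^2$. Also, we can write $z=q_1^\ell q_2^m\varepsilon$ with $m\in\Z$ and $\ord_b\varepsilon=0$. Modulo $\Lambda$, the map $(z,\id)$ equals $(\varepsilon,A^\ell)$. On the fibre of $\tilde Y$ over $b$, the element $\varepsilon$ acts as the constant $\varepsilon(b)\in\G$.

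The group $\Lambda$ permutes the simplices freely, with finitely many orbits. Hence the same is true for the $\G$-orbits $O$ over $b$. This proves (1).

Since $|k_b|\ge2$, no vertex in $k_b\Z^2$ is adjacent to $0$. So $D_0$ is disjoint from its other translates, and we get a closed embedding
$$i:D_0\times T\longrightarrow X .$$
Its image is a $z$-stable smooth divisor, on which $z$ acts as $(\varepsilon(b),A^\ell)$. Therefore the Gysin map $\eta\mapsto i_*(1\otimes\eta)$ intertwines $(A^\ell)^*$ and $z^*$.

The divisor $\sum_vD_v$ is principal. Hence the class $\nu\in H^2(D_0,\C)$ of the normal bundle of $D_0$ is minus the class of the toric boundary of $D_0$. In particular $\nu\ne0$. As
$$i^*i_*(1\otimes\eta)=\nu\otimes\eta ,$$
the Gysin map is injective on $H^*(T,\C)$. This proves (2).
\end{proof}

{\bf (3.3)} We use the following standard facts about a homeomorphism $g$ of a compact metric space.
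\begin{itemize}
\item[(a)] $h(g)$ is the supremum of the entropies of the ergodic invariant probability measures. In particular, if $g$ preserves each fibre of a continuous map to a metric space, then $h(g)$ is the supremum of the entropies on the fibres.
\item[(b)] Entropy does not change on passing to the quotient by a compact group acting continuously and commuting with $g$, if this group is finite or acts freely \cite{Bo}.
\item[(c)] For a continuous flow $(\phi_t)$, one has $h(\phi_t)=|t|\,h(\phi_1)$ \cite{Bo}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We first compute $h^*(z)$. Lemma \ref{lem:fibre}(2) with $p=2$ gives $h^*(z)\ge h_0|\tau_z(b)|$ for all $b\in S$.

For the opposite inequality, put $X^\circ:=\pi^{-1}(B^\circ)$. On a fibre $X_b$ with $b\in B^\circ$, the map $z$ acts as the element $z(b)$ of the connected group $\G$. So it acts trivially on the local systems $R^q\pi_*\C$ over $B^\circ$. By the Leray spectral sequence, it is unipotent on $H^*_c(X^\circ,\C)$. Next, let $O\times T$ be a stratum over $b\in S$. A translation acts trivially on $H^*_c(O,\C)$, so the spectral radius of $z^*$ on $H^*_c(O\times T,\C)$ is $\exp(h_0|\tau_z(b)|)$. By the long exact sequences for cohomology with compact supports, every eigenvalue of $z^*$ on $H^*(X,\C)$ occurs on $X^\circ$ or on one of these strata. This proves the formula for $h^*(z)$. The assertion on $H^3$ now follows from Lemma \ref{lem:fibre}(2) with $p=1$.

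We turn to $h(z)$. Let
$$M:=(\R\times T)/\bigl((t,p)\sim(t+1,A^{-1}p)\bigr),$$
and let $(\phi_t)$ be the flow on $M$ given by translation in the first factor. The map $\phi_1$ acts as $A$ on each fibre of $M\to\R/\Z$. So $h(\phi_t)=h_0|t|$ by (a) and (c).

Fix $b\in B^\circ$. Then $\chi:=\re\theta(b,\cdot):\G\to\R$ is a surjective homomorphism with $\chi(q_1(b))=1$ and $\chi(q_2(b))=0$. The group $K:=\ker\chi/\langle q_2(b)\rangle$ is compact. It acts freely on $X_b=(\G\times T)/\Lambda$ and commutes with $z$. The map $(x,p)\mapsto(\chi(x),p)$ identifies $X_b/K$ with $M$, and $z$ induces $\phi_{\tau_z(b)}$ on $M$. By (b),
$$h(z|X_b)=h_0|\tau_z(b)|\qquad(b\in B^\circ).$$

Now let $b\in S$. An ergodic measure on $X_b$ is carried by one stratum $O\times T$. Its entropy is at most the sum of the entropies of its projections to $O$ and to $T$. The first of these is zero, since a translation is an isometry. Hence $h(z|X_b)\le h_0|\tau_z(b)|$. The formula for $h(z)$ follows from (a) and the continuity of $\tau_z$.
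\end{proof}

\begin{lemma}\label{lem:canonical}
If $B$ is an elliptic curve, then the canonical bundle of $X$ is trivial.
\end{lemma}

\begin{proof}
Let $\eta_B$ be a non-zero holomorphic $1$-form on $B$, and $\eta_T$ a non-zero holomorphic $2$-form on $T$. The form
$$\eta_B\wedge\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2}\wedge\eta_T$$
is invariant under $U$ and under $A$. It extends to $\tilde Y\times T$ without zeros or poles, because
$dw\wedge dx_1/x_1\wedge dx_2/x_2=\pm\, d\xi_0\wedge d\xi_1\wedge d\xi_2$
in each chart of $W$.
\end{proof}

\begin{remark}\label{rem:H2}
The kernel of $H^2(X,\C)\to H^2(X^\circ,\C)$ is spanned by the components of the degenerate fibres, which $U$ permutes. On $H^2(X^\circ,\C)$ the group $U$ acts unipotently. So every $z\in U$ has spectral radius $1$ on $H^2(X,\C)$. On a K\"ahler manifold, positivity of entropy can be tested on $H^2$, and \cite{KOZ} uses this test as the definition. In our examples the test fails, and the entropy first appears in $H^3$. We do not know whether the rank of the action on $H^2$ alone is bounded in terms of the dimension.
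\end{remark}

\section{Simply connected examples}

In this section we kill the fundamental group of $X$ by a construction of Kummer type, without changing the entropies.

\medskip
{\bf (4.1)} From now on $B=\PP^1$, with coordinate $t$ and involution $\iota(t):=-t$. Fix $r\ge2$ and integers $k_1,\dots,k_r$ with $|k_i|\ge2$ and $\sum k_i=0$. We take
$$u:=\prod_{i=1}^r(t^2-i^2)^{k_i},\qquad S=\{\pm1,\dots,\pm r\},$$
and we choose the local coordinates so that $w_{-b}=w_b\circ\iota$. By Lemma \ref{lem:local}(1), the formula
$$j(t,x,p):=(-t,x^{-1},\sigma p)$$
defines an involution of $\tilde Y\times T$. For $z\in U$ we have $jzj=(z\circ\iota)^{-1}$. Since $u\circ\iota=u$ and $\sigma A\sigma=A^{-1}$, it follows that $j\gamma j=\gamma^{-1}$ for all $\gamma\in\Lambda$. So $j$ descends to $X$.

A fixed point of $j$ on $X$ lifts to a fixed point of some involution $\gamma j$, and it lies over $t=0$ or $t=\infty$. There the differential of $\gamma j$ is $-1$ on the factor $\tilde Y$. On the factor $T$ it is $A^m\sigma$ for some $m$, with eigenvalues $1$ and $-1$. Thus the fixed locus $F\subset X_0\cup X_\infty$ is a smooth curve, and $j$ acts as $-1$ on its normal bundle.

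Let $\hat X\to X$ be the blow-up along $F$. The fixed locus of $j$ on $\hat X$ is the exceptional divisor, a $\PP^3$-bundle over $F$. Hence
$$Z:=\hat X/\langle j\rangle$$
is a compact complex manifold of dimension $5$.

\medskip
{\bf (4.2)} The group $U^-:=\{z\in U\mid z\circ\iota=z^{-1}\}$ commutes with $j$, so it acts on $Z$. Put
$$\zeta_i:=\frac{i-t}{i+t}\qquad(1\le i\le r),$$
and let $G\cong\Z^{2r}$ be the subgroup of $U^-$ generated by the elements $(\zeta_i,1)$ and $(1,\zeta_i)$. Comparing divisors, we see that $U^-=\{\pm1\}^2\times G$.

\begin{theorem}\label{thm:Z}
$ $
\begin{itemize}
\item[(1)] $Z$ is simply connected.
\item[(2)] All the conclusions of Theorem \ref{thm:entropy} hold for $z\in G$ acting on $Z$.
\item[(3)] $h(z)>0$ for every $z\in G\setminus\{1\}$. In particular, $G$ acts faithfully on $Z$.
\end{itemize}
\end{theorem}

We need a lemma, which will be used again in Section 5.

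\begin{lemma}\label{lem:Ytilde}
$\tilde Y$ is simply connected, and every holomorphic function on it is constant.
\end{lemma}

\begin{proof}
The complement of $\PP^1\times\G$ in $\tilde Y$ is a proper analytic subset. So $\Z^2=\pi_1(\PP^1\times\G)$ maps onto $\pi_1(\tilde Y)$. Fix $b\in S$. The class $v\in\Z^2$ is represented by the loop $w\mapsto(w,w^v)$, $|w|=1/2$, near $b$. In a chart with $v_0=v$, this loop bounds the disc $(\xi_0,\xi_1,\xi_2)=(w,1,1)$, $|w|\le1/2$. Hence $\pi_1(\tilde Y)$ is trivial.

A holomorphic function on $\tilde Y$ is constant on each curve $\PP^1\times\{x\}$. It is also constant on the compact surface $D_0$ over $b$, which meets all these curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
(1) The space $X/\langle j\rangle$ is the quotient of the simply connected manifold $\tilde Y\times\C^2$ by the properly discontinuous group
$$\Gamma:=L\rtimes(\Lambda\rtimes\langle j\rangle).$$
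By Armstrong's theorem \cite{Ar}, its fundamental group is $\Gamma/\Gamma'$, where $\Gamma'$ is the normal subgroup generated by the elements having a fixed point. The elements $j$, $\gamma_1j$ and $\gamma_2j$ fix the points $(0,x,0)$ with $x^2=1$, $x^2=q_1(0)$ and $x^2=q_2(0)$, respectively. So $\Gamma'$ contains $j$ and $\Lambda$. Being normal, it also contains $(A-1)L=L$. Hence $X/\langle j\rangle$ is simply connected.

A tubular neighbourhood of a component $F'$ of $F$ in $X/\langle j\rangle$ retracts onto $F'$, and its preimage in $Z$ retracts onto a $\PP^3$-bundle over $F'$. These have the same fundamental group. By van Kampen's theorem, $\pi_1(Z)\cong\pi_1(X/\langle j\rangle)$.

(2) We have $z(0),z(\infty)\in\{\pm1\}^2$. So, after replacing $z$ by a power, we may assume that $z$ fixes $F$ pointwise and that $\ord_bz\in k_b\Z^2$ for all $b\in S$. Then $z$ acts linearly on each fibre $\PP^3$ of the exceptional divisor, and so has zero entropy on this divisor. By (3.3)(a) and (b), its topological entropies on $X$, $\hat X$ and $Z$ coincide.

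There is a $z$-equivariant inclusion
$$H^*(Z,\C)\subset H^*(\hat X,\C)\cong H^*(X,\C)\oplus H^*(F,\C)^{\oplus3}.$$
This gives the upper bound for $h^*(z)$ on $Z$. For $b\in S$, a neighbourhood of $X_b$ embeds equivariantly in $Z$. So the proof of Lemma \ref{lem:fibre}(2) applies to the divisor $D_0\times T\subset Z$. This gives the lower bounds, both for $h^*(z)$ and on $H^3(Z,\C)$.

(3) Suppose that $h(z)=0$. By (2), $\tau_z$ vanishes identically. Its values on $S$ show that $z_2$ has no zeros or poles, so $z_2=1$. The formula for $\tau_z$ then gives $|z_1|\equiv1$. Hence $z_1$ is constant, and $z_1=1$.
\end{proof}

\section{The full automorphism group}

We keep the notation of Section 4. The last ingredient for the theorems of the Introduction is the following.

\begin{theorem}\label{thm:aut}
$G$ has finite index in $\Aut(Z)$. In particular, $\Aut(Z)$ is discrete.
\end{theorem}

We show first that the fibration $\pi$ is intrinsic, and then we determine the automorphisms preserving its fibres.

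\begin{lemma}\label{lem:unique}
Every holomorphic map $X\to\PP^1$ factors through $\pi$.
\end{lemma}

\begin{proof}
A closed holomorphic $1$-form on $X$ lifts to an exact form $df$ on $\tilde Y\times\C^2$. By Lemma \ref{lem:Ytilde}, $f$ depends only on the second factor. So the form comes from an $A$-invariant holomorphic $1$-form on $T$, and is therefore zero.

Let $\psi:X\to C$ be the Stein factorization of a non-constant map $X\to\PP^1$. By the previous paragraph, $C\cong\PP^1$. By Blanchard's lemma \cite{Bl}, the action of a connected complex Lie group descends along a proper surjection with connected fibres between complex manifolds. So $\G$ acts on $C$. Being connected and commutative, it has a fixed point $c\in C$. Then $R:=\psi^{-1}(c)$ is a $\G$-stable hypersurface of $X$.

Let $b\in B^\circ$ be such that $X_b\not\subset R$. Suppose that $X_b$ meets $R$. The preimage of $R\cap X_b$ in $\G\times T$ is then of the form $\G\times R'$, where $R'\subset T$ is an $A$-stable curve. The class of $R'$ is a non-zero semipositive Hermitian form on $\C^2$, invariant under $A$. But an invariant form vanishes on both eigenvectors of $A$, and so it is zero if it is semipositive. This is a contradiction.

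Hence, for all but finitely many $b$, the map $\psi$ sends $X_b$ into $C\setminus\{c\}\cong\C$, and is constant there. Since $\pi$ has a section, $\psi$ factors through $\pi$.
\end{proof}

\begin{lemma}\label{lem:vertical}
The image of $U$ has finite index in $\Aut(X/B):=\{\varphi\in\Aut(X)\mid\pi\circ\varphi=\pi\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Ytilde}, $\pi_1(X)=L\rtimes\Lambda$. Its commutator subgroup is $(A-1)L=L$. So $H_1(X,\Z)=\Lambda$, and $\tilde Y\times T$ is the maximal abelian cover of $X$. Hence each $\varphi\in\Aut(X/B)$ lifts to an automorphism $\tilde\varphi$ of $\tilde Y\times T$ over $B$. Conjugation by $\tilde\varphi$ induces on $\Lambda=\Z^2$ the matrix $P'\in\GL(2,\Z)$ by which $\varphi$ acts on $H_1(X,\Z)$.

Every holomorphic map $T\to\G$ is constant. So is every holomorphic map $\tilde Y\to T$, by Lemma \ref{lem:Ytilde}. Therefore
$$\tilde\varphi=(\varphi_1,\varphi_2),\qquad\varphi_1\in\Aut(\tilde Y),\quad\varphi_2\in\Aut(T).$$

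For $b\in B^\circ$, the map $\varphi_1$ induces an automorphism of the compact torus $\G/\langle q_1(b),q_2(b)\rangle$, and such an automorphism is affine. Hence
$$\varphi_1(b,x)=(b,z(b)P(x)).$$
Here $z:B^\circ\to\G$ is holomorphic, and $P\in\GL(2,\Z)$ is a monomial automorphism of $\G$, which is independent of $b$ by continuity. The graph of $z$ extends to a section of $\tilde Y\to B$, namely $\varphi_1(B\times\{1\})$. Since $x_1$ and $x_2$ are meromorphic on $\tilde Y$, it follows that $z\in U$.

Conjugation by $\varphi_1$ takes multiplication by $q\in\langle q_1,q_2\rangle$ to multiplication by $P(q)$. Applying $\Log$, we obtain
$$P\circ(a+\sqrt{-1}\,s)=(a+\sqrt{-1}\,s)\circ P'$$
as $\R$-linear maps of $\C$, for every $s\in\R$. So $P=P'$, and $P$ commutes with $\sqrt{-1}$. Thus $P'$ is multiplication by one of the four units of $\Z[\sqrt{-1}]$. On a subgroup of index at most $4$ in $\Aut(X/B)$ we therefore have $P=P'=1$. For $\varphi$ in this subgroup, $\varphi_1\in U$, and $\varphi_2$ lies in the centralizer $C(A)$ of $A$ in $\Aut(T)$.

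An element of $C(A)$ fixes the unique fixed point $0$ of $A$. As $E$ has no complex multiplication, it belongs to $\GL(2,\Z)$. So $C(A)$ is the unit group of an order in $\Q(\sqrt5)$, and $\langle A\rangle$ has finite index in it. Finally, $U\times\langle A\rangle$ is generated by $U$ and $\Lambda$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aut}]
The function $t^2$ defines a map $\bar\pi:Z\to\PP^1$. Let $\varphi\in\Aut(Z)$. The pull-back of $\bar\pi\circ\varphi$ to $\hat X$ is constant on each exceptional $\PP^3$, so it descends to $X$. By Lemma \ref{lem:unique}, applied for $\varphi$ and for $\varphi^{-1}$, the map $\varphi$ induces an automorphism of the base of $\bar\pi$. This automorphism permutes the critical values $0,\infty,1^2,\dots,r^2$. Hence the group $\Aut(Z/\PP^1)$ of automorphisms preserving $\bar\pi$ has finite index in $\Aut(Z)$.

The manifold $\hat X$ is the normal double cover of $Z$ obtained by taking the square root $t$ of $\bar\pi$. So each element of $\Aut(Z/\PP^1)$ has a unique lift to $\hat X$ preserving $t$. The lift commutes with $j$, and hence preserves the fixed locus of $j$, which is the exceptional divisor. It permutes the fibres $\PP^3$, because every holomorphic map from $\PP^3$ to a curve is constant. So it descends to $X$. In this way $\Aut(Z/\PP^1)$ is identified with the centralizer of $j$ in $\Aut(X/B)$.

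Let $U'\subset U$ be the group of elements whose action on $X$ commutes with $j$. By Lemma \ref{lem:vertical}, the image of $U'$ has finite index in this centralizer. The kernel of $U\to\Aut(X)$ is $U\cap\Lambda=\langle q_2\rangle$. So $z\in U'$ if and only if
$$z\cdot(z\circ\iota)=q_2^m\quad\text{for some }m\in\Z .$$
The integer $m$ is even on a subgroup of index at most $2$ in $U'$. For $z$ in this subgroup, $zq_2^{-m/2}$ belongs to $U^-=\{\pm1\}^2\times G$ and acts on $X$ in the same way as $z$. This completes the proof.
\end{proof}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k_1=\dots=k_{r-1}=2$ and $k_r=-2(r-1)$ in (4.1). By Theorems \ref{thm:Z} and \ref{thm:aut}, $Z$ is simply connected, $G\cong\Z^{2r}$ has finite index in $\Aut(Z)$, and (1) holds. If $z\in G$ and $z_2=\prod\zeta_i^{n_i}$, then $\tau_z(\pm i)=\pm n_i/k_i$. Hence
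$$h^*(z)=h_0\max_{1\le i\le r}|n_i/k_i| .$$
So $N^*(G)$ is the kernel of the surjection $z\mapsto(n_1,\dots,n_r)\in\Z^r$. The assertion on $H^3$ is part of Theorem \ref{thm:Z}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Write $\|g\|=\max_{1\le i\le m}|\ell_i(g)|$, and choose $k\ge2$ such that every $k\ell_i$ takes integer values. Apply (4.1) with $m+1$ in place of $r$, and with $k_1=\dots=k_m=k$ and $k_{m+1}=-mk$. Let $g\in\Z^r$ act through
$$z_g:=\Bigl(1,\ \prod_{i=1}^m\zeta_i^{\,k\ell_i(g)}\Bigr)\in G .$$
The values of $\tau_{z_g}$ on $S$ are the numbers $\pm\ell_i(g)$ and $0$. So $h^*(g)=h_0\|g\|$ on $Z$, which is simply connected and has discrete automorphism group.

For the other assertion, pull $u$ and the $z_g$ back to an elliptic curve $B$ by a non-constant map $B\to\PP^1$. The ratios $\ord_bz_2/\ord_bu$ do not change. By Theorem \ref{thm:entropy} and Lemma \ref{lem:canonical}, the corresponding fivefold $X$ has the required properties.
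\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}]
Take $r=2$ and $k_1=-k_2=k\ge2$ in (4.1), and let $z=(1,\zeta_1)$. We now vary the parameter $a>0$. The entropy of $z$ on $Z$ is $h_0\,\mu(a)$, where
$$\mu(a):=\sup_{B^\circ}\frac{\bigl|s\log|\zeta_1|\bigr|}{a^2+s^2}.$$
For $a\le a'$ we have $(a/a')^2\mu(a)\le\mu(a')\le\mu(a)$. So $\mu$ is continuous.

On the real interval $1<t<2$, the function $s$ takes every real value, and $|\zeta_1|\le1/3$. Evaluating at a point where $s=a$, we get $\mu(a)\ge(\log3)/(2a)$. Thus $\mu(a)\to\infty$ as $a\to0$.

As $a\to\infty$, the function under the supremum tends to $0$ uniformly outside any neighbourhood of $S$. Near $S$ it is at most $\bigl|(\log|\zeta_1|)/s\bigr|$, which tends to $1/k$ at $t=\pm1$ and to $0$ at $t=\pm2$. So $\lim_{a\to\infty}\mu(a)\le1/k$.

Therefore the entropy of $z$ takes every value in $(h_0/k,\infty)$. Since $k$ can be arbitrarily large, the theorem follows.
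\end{proof}

\end{document}
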